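\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ri}{\operatorname{relint}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Bell violations on tensor products of real convex sets.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the CHSH inequality is violated in the maximal tensor product of two finite-dimensional convex bodies if and only if neither body is a simplex. Thus any two non-classical general probabilistic theories exhibit Bell nonlocality. This answers a question of Aubrun, Lami and Palazuelos, and it strengthens the solution of Barker's conjecture on tensor products of cones. The violating tensors have rank three and are built from affine diameters of the two bodies.
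\end{abstract}

\maketitle

\section{Introduction}

A Bell inequality is a bilinear inequality on a product of two convex sets. The simplest one is due to Clauser, Horne, Shimony and Holt~\cite{CHSH}. If $K,K'$ are convex bodies and $a_0,a_1:K\to[-1,1]$ and $b_0,b_1:K'\to[-1,1]$ are affine functions, then
\begin{equation}\label{eq:chsh}
a_0(x)\big(b_0(y)+b_1(y)\big)+a_1(x)\big(b_0(y)-b_1(y)\big)\leq 2\qquad\text{for all }(x,y)\in K\times K'.
\end{equation}
Let $C,C'$ be the cones over $K,K'$. Velasco's linearization functors~\cite{V} turn~(\ref{eq:chsh}) into a linear inequality on the tensor product $C\otimes C'$. Once linear, it can also be tested on the larger cone $\Hom(C^*,C')=(C^*\otimes C'^*)^*$, known as the maximal tensor product, and there it may fail. An example in~\cite[\S 5]{V} shows that it fails for two squares.

Which other pairs of bodies violate a Bell inequality in this way? In the language of general probabilistic theories, $K$ and $K'$ are state spaces, simplices are the classical theories, and a violation means that no local hidden variable model reproduces the joint statistics. Aubrun, Lami and Palazuelos~\cite[Discussion]{ALP} asked whether {\it every} pair of non-classical theories violates some Bell inequality. We show that the answer is yes, and that the single inequality~(\ref{eq:chsh}) always suffices (Theorem~\ref{Main}).

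The closest earlier result is the theorem of Aubrun, Lami, Palazuelos and Pl\'avala~\cite{ALPP}, conjectured by Barker~\cite{B} after work of Namioka and Phelps~\cite{NP}. It says that the two tensor products differ unless one of the cones is simplicial, that is, that entangled tensors exist. It was recently extended to infinite dimensions~\cite{Inf}. Entanglement is a weaker property than Bell nonlocality, already for quantum states~\cite{W}. Moreover entanglement depends only on the cones, whereas the functions allowed in~(\ref{eq:chsh}) depend on the bases $K$ and $K'$. Partial results on nonlocality, obtained through incompatible measurements, can be found in~\cite{WPF} and~\cite[Theorem 2.39]{L}. Antipodal points and a functional of CHSH type are already central in~\cite{ALPP}, but we do not use the results of that article and we obtain a new proof of its main theorem.

The article proceeds in four steps.
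\begin{enumerate}
\item In Section~\ref{Sec: Lin} we linearize the CHSH inequality, state the main theorem and give two criteria for a violation.
\item In Section~\ref{Sec: Diam} we study the normal cones at the ends of affine diameters. We show that every body other than a simplex is of one of two kinds, which we call {\it angular} and {\it rounded} (Theorem~\ref{Dichotomy}).
\item In Sections~\ref{Sec: Angular} and~\ref{Sec: Rounded} we construct the violating tensors.
\begin{enumerate}
\item If one body is angular we realize, up to an arbitrarily small error, the pattern of zero probabilities in Hardy's paradox~\cite{H}.
\item If both are rounded we add a small tangential term to a classically correlated state. The model is Gisin's argument~\cite{G} for weakly entangled qubits. The difficulty is that our boundaries need not have finite or positive curvature.
\end{enumerate}
\item In Section~\ref{Sec: Cons} we complete the proof. We also show that, in fixed dimensions, the violation is small only when one of the bodies is close to a simplex.
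\end{enumerate}
Our arguments use compactness in an essential way, and they leave one problem open. Does the theorem hold for infinite-dimensional compact convex sets, with Choquet simplices as the only exceptions?

\subsection*{Preliminaries}
Vector spaces are real and finite-dimensional. We regard a convex body as the base $K=\{x\in C:u(x)=1\}$ of a closed, pointed, full-dimensional cone $C\subseteq V$, where $u\in\inte C^*$. We put $\partial K=K\setminus\inte C$. The data of a second body $K'$ carry primes. For $\phi,\psi\in V^*$ we write $\phi\leq\psi$ if $\psi-\phi\in C^*$. An {\it effect} is a functional $e$ with $0\leq e\leq u$, and an {\it observable} is a functional $a$ with $-u\leq a\leq u$.

We give $V$ the norm $\|v\|=\max\{a(v):a\text{ an observable}\}$, whose unit ball is the convex hull of $K\cup-K$. Thus $\|v\|=u(v)$ for $v\in C$, and every $v\in V$ can be written as
\begin{equation}\label{eq:jordan}
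v=w_1-w_2\quad\text{with } w_1,w_2\in C\text{ and }\|v\|=u(w_1)+u(w_2).
\end{equation}

The {\it normal cone} at $x\in C$ is $N(x)=\{\phi\in C^*:\phi(x)=0\}$. We have $N(x+y)=N(x)\cap N(y)$, and $x\in\inte C$ if and only if $N(x)=\{0\}$. A point $y\in K$ is a {\it vertex} if $N(y)$ spans the hyperplane $y^\perp\subseteq V^*$. A point $x\in K$ is {\it smooth} if $N(x)$ is a ray. In that case $e_x$ denotes the generator of $N(x)$ whose maximum on $K$ is $1$. Let $\Sm$ be the set of all the effects $e_x$. A closed convex set with nonempty interior is the intersection of its supporting half-spaces at the points where the supporting hyperplane is unique~\cite[Theorem 18.8]{R}. So if $\dim V\geq 2$ then
\begin{equation}\label{eq:tangent}
C=\{v\in V: e(v)\geq 0\text{ for all }e\in\Sm\}.
\end{equation}

\section{Linearizing the CHSH inequality.}\label{Sec: Lin}

As in~\cite{V}, the cone $C\otimes C'\subseteq V\otimes V'$ is generated by the products $x\otimes y$ with $x\in C$ and $y\in C'$. We view $\omega\in V\otimes V'$ as a bilinear form on $V^*\times V'^*$, and we write $\omega(\phi,\cdot)\in V'$ for its contraction with $\phi\in V^*$.

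\begin{definition}
A tensor $\omega$ is {\bf positive} if $\omega(\phi,\psi)\geq 0$ for all $\phi\in C^*$ and $\psi\in C'^*$. Equivalently $\omega\in(C^*\otimes C'^*)^*$, or $\phi\mapsto\omega(\phi,\cdot)$ belongs to $\Hom(C^*,C')$. A {\bf state} is a positive tensor with $\omega(u,u')=1$. The {\bf CHSH value} of the pair $K,K'$ is
\[
S(K,K')=\sup\big\{\omega(a_0,b_0+b_1)+\omega(a_1,b_0-b_1)\big\},
\]
where $\omega$ ranges over the states, $a_0,a_1$ over the observables of $K$, and $b_0,b_1$ over those of $K'$.
\end{definition}

Every nonzero positive tensor is a positive multiple of a state. The expression in braces equals $\omega(a_0+a_1,b_0)+\omega(a_0-a_1,b_1)$, so $S(K,K')=S(K',K)$. A state and four observables define the probabilities $\frac14\omega(u\pm a_i,u'\pm b_j)$ of a Bell experiment. If these admit a local hidden variable model then the expression is at most $2$~\cite{CHSH}.

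\begin{theorem}\label{Main}
If neither $K$ nor $K'$ is a simplex then $S(K,K')>2$, and a value larger than $2$ is achieved by a state of tensor rank at most three. Otherwise $S(K,K')=2$.
\end{theorem}

The next lemma contains the easy half of the theorem and two ways of detecting a violation. Part~(\ref{CH}) is the Clauser--Horne form of the inequality~\cite{CH}.

\begin{lemma}\label{Criteria}
Let $\omega$ be a positive tensor.
\begin{enumerate}
\item\label{Easy} A state in $C\otimes C'$ gives a value of at most $2$. If $K$ or $K'$ is a simplex then $S(K,K')=2$.
\item\label{CH} If there are effects $e,f$ of $K$ and $g,h$ of $K'$ with
\[
\omega(e,g)+\omega(u-e,h)+\omega(f,u'-g-h)<0
\]
then $S(K,K')>2$.
\item\label{Norms} If there are observables $a_0,a_1$ of $K$ with
\[
\|\omega(a_0+a_1,\cdot)\|+\|\omega(a_0-a_1,\cdot)\|>2\,\omega(u,u')
\]
then $S(K,K')>2$.
\end{enumerate}
\end{lemma}

\begin{proof}
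(\ref{Easy}.) The first claim is the linearization of~(\ref{eq:chsh}). If $K$ is a simplex with vertices $x_i$ then the dual basis lies in $C^*$. So every positive tensor has the form $\sum x_i\otimes y_i$ with $y_i\in C'$. The value $2$ is attained when $a_i=u$ and $b_j=u'$.

(\ref{CH}.) Take $a_0=2f-u$, $a_1=u-2e$, $b_0=2g-u'$ and $b_1=2h-u'$. Expanding gives
\[
\omega(a_0,b_0+b_1)+\omega(a_1,b_0-b_1)=2\,\omega(u,u')-4\big(\omega(e,g)+\omega(u-e,h)+\omega(f,u'-g-h)\big).
\]

(\ref{Norms}.) Choose observables $b_0$ and $b_1$ at which the two norms are attained.
\end{proof}

We will verify positivity by means of the following compactness statement.

\begin{lemma}\label{Compact}
Let $x\in C$ and $y,\tau\in V$, and assume that $|\phi(\tau)|<\phi(y)$ for every nonzero $\phi\in N(x)$. Then there is $M>0$ such that
\[
|\phi(\tau)|\leq\phi(y)+M\phi(x)\quad\text{for all }\phi\in C^*.
\]
The inequality remains true, with the same $M$, for all triples sufficiently close to $(x,y,\tau)$.
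\end{lemma}

\begin{proof}
Let $\Phi$ be the compact set of unit vectors in $C^*$. The open subsets of $\Phi$ defined by $|\phi(\tau)|<\phi(y)+M\phi(x)$ increase with $M$, and by hypothesis they cover $\Phi$. So one of them equals $\Phi$. A strict inequality on a compact set survives small perturbations.
\end{proof}

\section{Affine diameters of convex bodies.}\label{Sec: Diam}

\begin{definition}
A {\bf diameter} of $K$ is a triple $(x,y,p)$ consisting of points $x,y\in K$ and an effect $p$ such that $p(x)=0$, $p(y)=1$ and $x+y\in\inte C$.
\end{definition}

Geometrically, $[x,y]$ is a chord through the interior of $K$ which joins two parallel supporting hyperplanes. If $(x,y,p)$ is a diameter then so is $(y,x,u-p)$. For a smooth point $x$ define the {\it opposite face}
\[
F_x=\{y\in K:e_x(y)=1\}.
\]
For every $y\in F_x$ the triple $(x,y,e_x)$ is a diameter, because $N(x)\cap N(y)=\{0\}$.

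\begin{definition}
The body $K$ is {\bf angular} if it has a diameter $(x,y,p)$ with $p\notin\ri N(x)$. It is {\bf rounded} if it is not angular and there is a smooth point $x$ such that some point of $F_x$ is not a vertex.
\end{definition}

\begin{lemma}\label{Opposite}
Assume that $K$ is not angular. Let $x$ be a smooth point and let $q=u-e_x$. Then for every $y\in F_x$,
\[
N(y)=\{\phi\in C^*:\phi\leq Mq\text{ for some }M>0\}.
\]
In particular, either no point of $F_x$ is a vertex or $F_x$ consists of a single vertex.
\end{lemma}

\begin{proof}
Since $(y,x,q)$ is a diameter we have $q\in\ri N(y)$. So for every $\phi\in N(y)$ we have $Mq-\phi\in N(y)$ when $M$ is large. The reverse inclusion follows from $q(y)=0$. Thus all points of $F_x$ have the same normal cone. A vertex is the only point of $K$ annihilated by its normal cone.
\end{proof}

\begin{theorem}\label{Dichotomy}
A convex body $K$ which is not a simplex has the following two properties.
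\begin{enumerate}
\item\label{Two} There are distinct $e,f\in\Sm$ and a point $y\in K$ with $e(y)=1$ and $f(y)>0$.
\item\label{AorR} $K$ is angular or rounded.
\end{enumerate}
\end{theorem}

\begin{proof}
(\ref{Two}.) For each $e\in\Sm$ choose $y_e\in K$ with $e(y_e)=1$. If the claim fails then $f(y_e)=0$ for all $f\neq e$, so $\Sm$ is linearly independent. By~(\ref{eq:tangent}) it also spans $V^*$, because $C$ is pointed. Hence $\Sm$ is a basis, and~(\ref{eq:tangent}) shows that $K$ is a simplex.

(\ref{AorR}.) Suppose that $K$ is neither angular nor rounded. By Lemma~\ref{Opposite}, each $e\in\Sm$ takes the value $1$ at a unique point $y_e\in K$, and this point is a vertex. Let $Y=\{y_e:e\in\Sm\}\subseteq\partial K$. For $y\in Y$ let
\[
U(y)=\{x\in\partial K:x+y\in\inte C\}.
\]
We claim that {\it every $x\in U(y)$ is smooth and satisfies $e_x(y)=1$.} Fix $y\in Y$ and write $U=U(y)$.

First we show that $U$ is connected. For $w\in\inte C$ let $t(w)=\max\{t:w-ty\in C\}$. This function is positive and concave, hence continuous. The vector $w-t(w)y$ is a nonzero boundary point of $C$, and its positive multiple in $K$ belongs to $U$. Every $x\in U$ arises in this way from $w=x+y$. Indeed, a nonzero $\phi\in N(x)$ has $\phi(y)>0$, which forces $t(x+y)=1$. So $U$ is a continuous image of $\inte C$.

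Let $H=\{\phi\in V^*:\phi(y)=1\}$. For $x\in U$ the set $\Delta(x)=N(x)\cap H$ is a compact convex base of $N(x)$. Suppose that $x_n\to x$ in $U$ and $\phi_n\in\Delta(x_n)$. Then $\phi_n(x_n+y)=1$ and $x+y\in\inte C$. So the $\phi_n$ are bounded, and their limit points lie in $\Delta(x)$. It follows that for each closed set $Z\subseteq H$, the set of $x\in U$ with $\Delta(x)\cap Z\neq\emptyset$ is closed in $U$.

Now let $O=\{\phi\in H:\phi\leq u\}=u-N(y)$. Since $y$ is a vertex, the interior of $O$ in $H$ is $O^\circ=u-\ri N(y)$. If $\phi\in\Delta(x)\cap O$ then $(y,x,u-\phi)$ is a diameter, and so $\phi\in O^\circ$ because $K$ is not angular. Thus the convex set $\Delta(x)$ misses the boundary of $O$, and it lies either in $O^\circ$ or in $H\setminus O$. This splits $U$ into two sets. Both are closed, as we see by taking $Z=O$ and $Z=H\setminus O^\circ$. The first is nonempty, since it contains any smooth point $x$ with $F_x=\{y\}$. By connectedness $\Delta(x)\subseteq O$ for all $x\in U$.

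Consequently $(x,y,\phi)$ is a diameter for every $x\in U$ and every $\phi\in\Delta(x)$. As $K$ is not angular, all nonzero elements of $N(x)$ lie in its relative interior. Hence $N(x)$ is a ray and $\Delta(x)=\{e_x\}$. This proves the claim.

Let $f=e_z\in\Sm$ and $y\in Y$. If $f(y)>0$ then $z\in U(y)$, so $f(y)=1$ by the claim. Therefore
\begin{equation}\label{eq:delta}
f(y_f)=1\qquad\text{and}\qquad f(y)=0\ \text{ for all }y\in Y\setminus\{y_f\}.
\end{equation}
In particular $Y$ is linearly independent, and so it is finite. The sum $w$ of its elements satisfies $f(w)=1$ for all $f\in\Sm$. Since $\Sm$ is bounded,~(\ref{eq:tangent}) gives $w\in\inte C$, and hence $|Y|\geq 2$.

For $y\in Y$ consider the point $x=(w-y)/(|Y|-1)$ of $K$. By~(\ref{eq:delta}) it is annihilated by every $f\in\Sm$ with $y_f=y$, and $N(x+y)=N(w)=\{0\}$. So $x\in U(y)$. By the claim $x$ is smooth, and thus there is only one such $f$. Then~(\ref{eq:delta}) says that $f(y_e)=0$ whenever $f\neq e$, which contradicts part~(\ref{Two}).
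\end{proof}

\begin{example}
Every face of a polytope contains a vertex. So by Lemma~\ref{Opposite} no polytope is rounded, and every polytope other than a simplex is angular. A body of dimension at least two whose boundary points are all smooth is rounded. So is the set of density matrices of size at least two. Indeed, in a diameter $(x,y,p)$ of that set the matrix $p$ is the orthogonal projection onto $\ker x$, which lies in $\ri N(x)$.
\end{example}

\section{Violations for angular bodies.}\label{Sec: Angular}

\begin{theorem}\label{Angular}
If $K$ is not a simplex and $K'$ is angular then $S(K,K')>2$.
\end{theorem}

\begin{proof}
Take $e,f,y$ as in Theorem~\ref{Dichotomy}(\ref{Two}), and smooth points $x,z$ with $e=e_x$ and $f=e_z$. We have $f(x)>0$ because $f\neq e$. Put $x_0=x/f(x)$ and $x_1=y/f(y)$, so that
\begin{equation}\label{eq:alice}
e(x_0)=0,\qquad (u-e)(x_1)=0,\qquad f(x_0)=f(x_1)=1,\qquad f(z)=0.
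\end{equation}
Let $m=x_0+x_1$ and $\tau=x_0-x_1$.

Let $(\gamma,c,g)$ be a diameter of $K'$ with $g\notin\ri N(\gamma)$. The set $\Delta=\{\psi\in N(\gamma):\psi(c)=1\}$ is a compact base of $N(\gamma)$, and $g$ lies on its relative boundary. So some nonconstant affine function on $\Delta$ attains its maximum at $g$. Normalize it to have range $[-1,1]$. Since the affine hull of $\Delta$ misses the origin, this function is evaluation at a vector $v\in V'$. Let $h$ be an effect which is a positive multiple of a point of $\Delta$ where the minimum is attained. Then $|\psi(v)|\leq\psi(c)$ for all $\psi\in N(\gamma)$, and
\begin{equation}\label{eq:bob}
g(\gamma)=h(\gamma)=0,\qquad g(c-v)=h(c+v)=0,\qquad g(c)=1,\qquad h(c)>0.
\end{equation}

Fix $\eps>0$. Apply Lemma~\ref{Compact} first to the triple $(\gamma,(1+\eps)c,v)$, which gives a constant $M$. Then apply it to $(z,\eps m,M\tau)$. This is allowed because $N(z)$ is generated by $f$, and $f(\tau)=0<f(m)$. We obtain $M,W>0$ such that, for all $\phi\in C^*$ and $\psi\in C'^*$,
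\[
|\psi(v)|\leq(1+\eps)\psi(c)+M\psi(\gamma),\qquad M|\phi(\tau)|\leq\eps\phi(m)+W\phi(z).
\]
Together with $|\phi(\tau)|\leq\phi(m)$ these inequalities give
\[
|\phi(\tau)\psi(v)|\leq(1+\eps)\phi(m)\psi(c)+\big(\eps\phi(m)+W\phi(z)\big)\psi(\gamma).
\]
Hence the tensor
\begin{align*}
\omega&=m\otimes\big((1+\eps)c+\eps\gamma\big)+\tau\otimes v+Wz\otimes\gamma\\
&=x_0\otimes(c+v)+x_1\otimes(c-v)+\eps\,m\otimes(c+\gamma)+Wz\otimes\gamma
\end{align*}
is positive.

We evaluate $\omega(e,g)+\omega(u-e,h)+\omega(f,u'-g-h)$ on the second expression, using~(\ref{eq:alice}) and~(\ref{eq:bob}). The first two summands of $\omega$ together contribute
\[
0+0+2(u'-g-h)(c)=-2h(c).
\]
The third contributes $\eps$ times a number which does not depend on $\eps$. The last contributes nothing, whatever the size of $W$, because $g(\gamma)=h(\gamma)=f(z)=0$. For small $\eps$ the total is negative, and Lemma~\ref{Criteria}(\ref{CH}) applies.
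\end{proof}

\section{Violations for rounded bodies.}\label{Sec: Rounded}

In a rounded body there are short chords which are almost parallel to both supporting hyperplanes of a diameter. We select the flattest such chord of each length $s$. Its depth $D(s)$ takes the place of curvature.

\begin{lemma}\label{Chords}
Let $K$ be rounded. There are a diameter $(x,y,p)$ and, for all small $s>0$, points $k_s\in K$ with $\|k_s-y\|=s$, such that the data
\[
q=u-p,\qquad D(s)=q(k_s),\qquad \tau_s=(k_s-y)/s
\]
have the following properties.
\begin{enumerate}
\item\label{Small} $D(s)/s\to 0$ as $s\to 0$.
\item\label{NoPoint} No point $k\in K$ satisfies both $\|k-(y-10s\tau_s)\|\leq 6s$ and $q(k)\leq 3D(s)$.
\item\label{Limit} Every limit point of $\tau_s$, as $s\to0$, is annihilated by $N(x)$ and by $N(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a smooth point such that $F=F_x$ contains a point which is not a vertex, and let $p=e_x$. By Lemma~\ref{Opposite} no point of $F$ is a vertex.

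(\ref{Small}.) and (\ref{NoPoint}.) Suppose first that $F$ has more than one point. Choose $y,y^*\in F$ at maximal distance $\delta$ and let $k_s=y+s(y^*-y)/\delta$. Then $D(s)=0$. The vector $y-10s\tau_s$ is at distance $\delta+10s$ from $y^*$, and so at distance at least $10s$ from every point of $F$. Both claims follow.

Suppose now that $F=\{y\}$. For $0<s\leq\|x-y\|$ let $k_s$ minimize $q$ on $\{k\in K:\|k-y\|=s\}$. Then $D(s)>0$. Contracting towards $y$ shows that
\begin{equation}\label{eq:ratio}
\frac{D(s)}{s}\leq\frac{q(k)}{\|k-y\|}\qquad\text{for all }k\in K\text{ with }\|k-y\|\geq s.
\end{equation}
A point $k\in K$ within distance $6s$ of $y-10s\tau_s$ has $\|k-y\|\geq 4s$. So $q(k)\geq 4D(s)>3D(s)$, which proves~(\ref{NoPoint}).

Since $y$ is not a vertex, $N(y)$ and $p$ do not span $V^*$. Let $\sigma$ be a unit vector annihilated by both. As $q\in N(y)$, we have $q(\sigma)=u(\sigma)=0$. Given $0<\eta<1/2$, Lemma~\ref{Compact} applied to $(y,\eta x,\sigma)$ gives $M$ with $\sigma+\eta x+My\in C$. The point $k=(\sigma+\eta x+My)/(\eta+M)$ of $K$ satisfies
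\[
\frac{q(k)}{\|k-y\|}=\frac{\eta}{\|\sigma+\eta(x-y)\|}\leq\frac{\eta}{1-2\eta}.
\]
Since $\eta$ is arbitrary,~(\ref{eq:ratio}) proves~(\ref{Small}).

(\ref{Limit}.) Let $\tau$ be a limit point and let $\phi\in N(y)$. By Lemma~\ref{Opposite} we have $\phi\leq Mq$ for some $M$. So $0\leq\phi(\tau_s)\leq MD(s)/s$, and $\phi(\tau)=0$. In particular $q(\tau)=0$. Since $u(\tau)=0$ we also get $p(\tau)=0$, and $p$ generates $N(x)$.
\end{proof}

\begin{theorem}\label{Rounded}
If $K$ and $K'$ are rounded then $S(K,K')>2$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{Chords} to both bodies. Choose a sequence of values $s\to0$ along which $\tau_s\to\tau$ and $\tau_s'\to\tau'$. After passing to a subsequence, and exchanging the bodies if necessary, we may assume that $D(s)\leq D'(s)$. From now on $s$ is a sufficiently small term of this sequence. We abbreviate $D=D(s)$ and $D'=D'(s)$, and we recall that both are $o(s)$. Let
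\[
y_s=y+\tfrac s2\tau_s,\qquad y_s'=y'+\tfrac s2\tau_s'
\]
be the midpoints of the two chords.

The vectors $x,y,\tau$ are linearly independent, because $p$ and $q$ vanish on $\tau\neq0$ and are independent on the span of $x$ and $y$. Since $(x,y_s,\tau_s)\to(x,y,\tau)$, there is a constant $\kappa>0$, independent of $s$, and there are observables $a_1=a_1(s)$ with
\[
a_1(x)=a_1(y_s)=0,\qquad a_1(\tau_s)=\kappa.
\]
Put $L=10/\kappa$ and define
\[
\omega=y_s\otimes y_s'+s\,x\otimes x'+Ls\,\tau_s\otimes\tau_s'.
\]

{\it The tensor $\omega$ is positive.} For $\phi\in C^*$ write $\alpha=\phi(x)$, $\beta=\phi(y_s)$ and $t=|\phi(\tau_s)|$. Define $\alpha',\beta',t'$ in the same way from $\psi\in C'^*$. Let $\eta=1/(2L)$. There are constants $M$ and $M_1$, independent of $s$ and $\phi$, such that
\begin{equation}\label{eq:three}
t\leq\frac{2\beta}{s},\qquad t\leq\max(\eta\beta,\,M\alpha),\qquad t\leq\max\Big(\frac{\eta}{M}\alpha,\,M_1\beta\Big).
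\end{equation}
The first inequality holds because $y_s\pm\frac s2\tau_s\in K$. The second follows from Lemma~\ref{Compact} applied to $(x,\frac\eta2y,\tau)$. Once $M$ is fixed, the third follows from the same lemma applied to $(y,\frac{\eta}{2M}x,\tau)$. In both applications the hypothesis holds by Lemma~\ref{Chords}(\ref{Limit}) and because $x+y\in\inte C$. We use the last sentence of Lemma~\ref{Compact} to replace $y,\tau$ by $y_s,\tau_s$. We choose $M$, and then $M_1$, so that~(\ref{eq:three}) also holds for the primed quantities.

There are now three cases.
\begin{itemize}
\item If $t\leq\eta\beta$ or $t'\leq\eta\beta'$, the first inequality for the other body gives $tt'\leq\beta\beta'/(Ls)$.
\item Otherwise $t\leq M\alpha$ and $t'\leq M\alpha'$. If moreover $t\leq\eta\alpha/M$ or $t'\leq\eta\alpha'/M$, then $tt'\leq\eta\alpha\alpha'\leq\alpha\alpha'/L$.
\item In the remaining case $tt'\leq M_1^2\beta\beta'$, which is at most $\beta\beta'/(Ls)$ for small $s$.
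\end{itemize}
In every case $Ls\,tt'\leq\beta\beta'+s\alpha\alpha'$, and so $\omega(\phi,\psi)\geq 0$.

{\it The tensor $\omega$ gives a violation.} We have $\omega(u,u')=1+s$. The observable $a_0=p-q$ satisfies $a_0(y_s)=1-D$, $a_0(x)=-1$ and $a_0(\tau_s)=-2D/s$. Therefore
\[
v_\pm:=\omega(a_0\pm a_1,\cdot)=(1-D)\,y_s'-s\,x'+(\pm10s-2LD)\,\tau_s'.
\]
By Lemma~\ref{Criteria}(\ref{Norms}) it suffices to derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
\|v_+\|+\|v_-\|\leq 2(1+s).
\end{equation}
For the observable $b=p'-q'$ we compute
\[
b(v_+)+b(v_-)=2\Big((1-D)(1-D')+s+\frac{4LDD'}{s}\Big)\geq 2(1+s)-4D'.
\]
Since $\|v_+\|\geq b(v_+)$, the assumption~(\ref{eq:assume}) gives $\|v_-\|-b(v_-)\leq 4D'$. Write $v_-=w_1-w_2$ as in~(\ref{eq:jordan}). Then $\|v_-\|-b(v_-)=2q'(w_1)+2p'(w_2)$, so
\begin{equation}\label{eq:defect}
q'(w_1)+p'(w_2)\leq 2D'.
\end{equation}

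The formula for $v_-$ shows that $q'(v_-)=-s+o(s)$. Hence, by~(\ref{eq:defect}),
\[
\|w_2\|=p'(w_2)+q'(w_1)-q'(v_-)=s+o(s).
\]
Consider the vector
\[
r:=w_1-(y'-10s\tau_s')=\tfrac s2\tau_s'-s\,x'+w_2-D\,y_s'-2LD\,\tau_s'.
\]
Its norm is at most $\frac52s+o(s)$, and so at most $3s$. Since $u'(w_1)=1+u'(r)$, the point $k=w_1/u'(w_1)$ of $K'$ satisfies $\|k-w_1\|=|u'(r)|\leq 3s$. Thus
\[
\|k-(y'-10s\tau_s')\|\leq 6s\qquad\text{and}\qquad q'(k)\leq\frac{2D'}{1-3s}\leq 3D'.
\]
This contradicts Lemma~\ref{Chords}(\ref{NoPoint}) for $K'$.
\end{proof}

\section{Nonlocality and the distance to the simplex.}\label{Sec: Cons}

\begin{proof}[Proof of Theorem~\ref{Main}]
Lemma~\ref{Criteria}(\ref{Easy}) covers the case in which one body is a simplex. Otherwise each body is angular or rounded, by Theorem~\ref{Dichotomy}. If one of them is angular we use Theorem~\ref{Angular} and the symmetry of $S$. If both are rounded we use Theorem~\ref{Rounded}. In both proofs the violating tensor is a sum of three products.
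\end{proof}

A state whose value exceeds $2$ does not lie in $C\otimes C'$. So we recover the main theorem of~\cite{ALPP}: the equality $C\otimes C'=(C^*\otimes C'^*)^*$ forces one of the cones to be simplicial.

\begin{remark}
The rank three in Theorem~\ref{Main} cannot be lowered. Let $\omega$ be a positive tensor of rank at most two. The vectors $\omega(\cdot,\psi)$ with $\psi\in C'^*$ lie in $C$ and span a space $E$ of dimension at most two. So the cone $C\cap E$ is generated by a basis $(x_i)$ of $E$. Writing $\omega=\sum x_i\otimes y_i$ we find that $y_i\in C'$, and thus $\omega\in C\otimes C'$.
\end{remark}

The authors of~\cite{ALP} also asked for a lower bound on the violation in terms of the non-classicality of the two factors. Theorem~\ref{Main} implies that such a bound exists in each pair of dimensions, although our argument does not make it explicit.

\begin{definition}
Let $d(K)$ be the infimum of the numbers $\lambda\geq1$ for which there are a simplex $T$ and a point $o\in K$ with $K\subseteq T\subseteq o+\lambda(K-o)$. This is the Banach--Mazur distance from $K$ to the simplex.
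\end{definition}

\begin{cor}
Let $K,K'$ be convex bodies of dimensions $n,n'\geq 2$.
\begin{enumerate}
\item\label{Upper} $S(K,K')\leq 2+4\big(\min\{d(K),d(K')\}-1\big)$.
\item\label{Lower} For every $\eps>0$ there is $\delta=\delta(n,n',\eps)>0$ such that $S(K,K')\geq 2+\delta$ whenever $\min\{d(K),d(K')\}\geq 1+\eps$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $B$ be a convex body with $K\subseteq B\subseteq o+\lambda(K-o)$, where $o\in K$. Every state of the pair $K,K'$ is a state of the pair $B,K'$. Every observable of $K$ is bounded in absolute value by $2\lambda-1$ on $B$. Hence
\begin{equation}\label{eq:mono}
S(K,K')\leq(2\lambda-1)\,S(B,K').
\end{equation}

(\ref{Upper}.) Apply~(\ref{eq:mono}) with $B$ a simplex, and use the symmetry of $S$.

(\ref{Lower}.) Otherwise there are pairs $K_j,K_j'$ with $d(K_j),d(K_j')\geq1+\eps$ and $S(K_j,K_j')\to2$. Both $S$ and $d$ are affine invariants. By John's theorem we may therefore place each body between the Euclidean unit ball and a fixed multiple of it. By Blaschke's selection theorem, after passing to a subsequence, there are convex bodies $K_\infty,K_\infty'$ and numbers $\lambda_j\to1$ with
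\[
\lambda_j^{-1}K_\infty\subseteq K_j\subseteq\lambda_jK_\infty,\qquad\lambda_j^{-1}K'_\infty\subseteq K'_j\subseteq\lambda_jK'_\infty.
\]
If $K_\infty$ were a simplex we would have $d(K_j)\leq\lambda_j^2$, which is false for large $j$. The same applies to $K'_\infty$. On the other hand, using~(\ref{eq:mono}) in each variable gives
\[
S(K_\infty,K'_\infty)\leq(2\lambda_j^2-1)^2\,S(K_j,K_j')\longrightarrow 2.
\]
This contradicts Theorem~\ref{Main}.
\end{proof}

\end{document}
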